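\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovm}{\overline m}
\newcommand{\hO}{\widehat\Omega}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\title{Analytic torsion and intersection torsion of pseudomanifolds}
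\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Cheeger--M\"uller theorem identifies the analytic torsion of a closed manifold with its Reidemeister torsion. The corresponding problem for pseudomanifolds, in which one uses the torsion of intersection chains, goes back to Dar (1987) and has been studied for singularities of depth one. We treat all finite triangulated pseudomanifolds, of any depth and without Witt condition, for any metric quasi-isometric to a piecewise flat one.

We prove that the quotient of the analytic torsions of two unitary representations of the same rank equals the quotient of their intersection torsions. More generally, the logarithms of the two torsions differ by a sum of local terms. The proof starts from the residual decomposition of simplicial intersection chains, due to Chataur, Saralegi-Aranguren and Tanr\'e, and establishes an analytic counterpart of it for $L^2$ forms.
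\end{abstract}

\maketitle

The torsion of a closed Riemannian manifold, with coefficients in a flat unitary bundle, can be obtained in two ways. The cochains of a triangulation give the Reidemeister torsion $\tau$. The zeta functions $\zeta_j$ of the Hodge Laplacians give the analytic torsion,
\begin{equation*}
\log T=\frac12\sum_j(-1)^j\,j\,\zeta_j'(0).\tag{$*$}
\end{equation*}
The equality $T=\tau$ was conjectured by Ray and Singer \cite{RS} and proved by Cheeger \cite{Ch79} and M\"uller \cite{Mu}.

\medskip
Let us recall what is known for singular spaces. Cheeger \cite{Ch80,Ch83} developed the Hodge theory of pseudomanifolds and identified their $L^2$-cohomology with the dual of middle intersection homology. In 1987, Dar \cite{Dar} defined the intersection R-torsion of a pseudomanifold and raised the problem of comparing it with the analytic torsion.

For isolated conical singularities, the work on this problem includes Vertman's computation for a cone \cite{Ve}, Lesch's gluing formula \cite{Le}, and the comparison theorems of Ludwig \cite{Lu} and of Hartmann and Spreafico \cite{HS}. In these theorems the equality $T=\tau$ has to be corrected by terms attached to the singular points. For one smooth singular stratum, Mazzeo and Vertman \cite{MV} studied the dependence of $T$ on the metric, and Albin, Rochon and Sher \cite{ARS} proved a Cheeger--M\"uller theorem under parity and spectral gap assumptions. In all these results the links are smooth. We know of no comparison theorem for singularities of higher depth.

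\medskip
Our objective is such a theorem, with no restriction on the singularities. We consider \emph{triples} $(K,g,E)$. Here $K$ is a finite simplicial pseudomanifold, possibly with boundary, $g$ is a measurable metric quasi-isometric to a piecewise flat one, and $E$ is a flat unitary bundle on the regular part of $K$. The Laplacians are those of the maximal $L^2$ de Rham complex. The number $\tau$ is the torsion of the simplicial intersection chains of the barycentric subdivision, for the lower middle perversity. The \emph{type} of a vertex is the isomorphism class of its star, with the metric and the bundle. Corollaries \ref{cor:ratio} and \ref{cor:local} give the following statement.

\begin{maintheorem}
\begin{enumerate}[\rm(i)]
\item Let $E_1$, $E_2$ be flat unitary bundles of the same rank on $|K|$. The functions $\zeta_j(z;E_1)-\zeta_j(z;E_2)$ are entire, so that $(*)$ defines the quotient of the analytic torsions, and
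$$\frac{T(K,g,E_1)}{T(K,g,E_2)}=\frac{\tau(K,g,E_1)}{\tau(K,g,E_2)}.$$
\item There is a real function $c$ on the set of types such that
$$\log T(K,g,E)=\log\tau(K,g,E)+\sum_{v\ \mathrm{vertex\ of}\ K}c(\mathrm{type\ of\ }v)$$
for every triple whose zeta functions are regular at $0$.
\end{enumerate}
\end{maintheorem}

Part (i) needs no asymptotic expansion of the heat trace. The regularity required in (ii) is only there to give a meaning to $T$. It holds, for instance, for closed piecewise flat Witt spaces and bundles defined on $|K|$. We do not evaluate the local terms in closed form, as the papers quoted above do in depth one.

\medskip
The first difficulty is combinatorial. Intersection chains have no basis made of simplices, and their skeletal filtration does not split into local pieces. Chataur, Saralegi-Aranguren and Tanr\'e \cite{CST} overcome this defect, in their comparison of simplicial and singular intersection homology, with the \emph{residual complex}. They remove first the simplices of the deepest stratum, the \emph{clots}, and obtain a quotient that is a direct sum of relative complexes of joins. We observe that this decomposition is orthogonal. As a result, the intersection torsion satisfies an exact inclusion--exclusion formula over the dual blocks (Proposition \ref{prop:comb}).

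We then look for the same formula for $L^2$ forms. On the \v Cech--de Rham complex of the open stars, we consider the differentials $d+s\delta$. At $s=0$ this complex splits into its pieces, and as $s\to\infty$ its spectrum goes to infinity. The variation in between is local, by finite propagation speed. Several ingredients of this part are borrowed. The variation formula is that of Ray and Singer. The deformation is modelled on Witten's, as used in \cite{BZ}. The device of comparing two locally isomorphic systems, so that local terms cancel, appears in \cite{Mu,BFK,Br}.

\medskip
All vector spaces are complex. The letters $C$ and $a$ denote positive constants that may change from line to line. Sections 1--4 prepare the two sides of the comparison, which is made in Section 5.

\tableofcontents

\section{Polyhedral setting}

\begin{quote}
We fix the spaces, the metrics and the coefficients, and say what a local term is. We also recall how a \v Cech resolution acts on determinant lines.
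\end{quote}

A \emph{pseudomanifold} of dimension $n\geq1$ is a finite simplicial complex $K$ in which every simplex is a face of an $n$-simplex, and every $(n-1)$-simplex is a face of at most two $n$-simplices. We set $X=|K|$ and $\Sigma=|K^{(n-2)}|$. The \emph{regular part} $X\setminus\Sigma$ is a manifold with boundary, whose interior is denoted $X^\circ$. Giving length $1$ to all edges defines a flat metric $g_0$ on $X^\circ$.

\begin{definition}
A \emph{triple} $(K,g,E)$ consists of a pseudomanifold $K$, a measurable Riemannian metric $g$ on $X^\circ$ with $C^{-1}g_0\leq g\leq Cg_0$, and a flat unitary bundle $E$ of finite rank on $X\setminus\Sigma$.
\end{definition}

All piecewise flat metrics are allowed. So are manifolds with isolated conical singularities: one triangulates smoothly the complement of the cones and extends the triangulation conically.

\subsection{Stars and blocks}
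Let $t_v$ be the barycentric coordinate of a vertex $v$. For $\sigma\in K$, we denote by $L_\sigma$ its link, by $\St\sigma=\sigma*L_\sigma$ its closed star, and by
$$U_\sigma=\{x\in X\mid t_v(x)>0\text{ for all }v\in\sigma\}$$
its open star. The complex $\St\sigma$ is a pseudomanifold and $|\St\sigma|^\circ=U_\sigma\cap X^\circ$.

A simplex of the barycentric subdivision $K'$ is written $\xi=[\widehat\sigma_0,\dots,\widehat\sigma_i]$, with $\sigma_0\subsetneq\dots\subsetneq\sigma_i$. We call $\sigma_0$ the \emph{root} of $\xi$. The simplices whose root contains $\sigma$ form the \emph{dual block} $B_\sigma\subset U_\sigma$. We have $B_\sigma=\widehat\sigma*\partial B_\sigma$, where $\partial B_\sigma$ is the union of the $B_\rho$ with $\rho\supsetneq\sigma$.

We set $K^+=K\cup\{\emptyset\}$, $U_\emptyset=X$ and $B_\emptyset=K'$. The number of vertices of $\sigma\in K^+$ is denoted $p(\sigma)$.

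\begin{definition}\label{def:type}
Two vertices $v$, $\tilde v$ of triples $(K,g,E)$, $(\tilde K,\tilde g,\tilde E)$ have the same \emph{type} if there is a simplicial isomorphism $\St v\to\St\tilde v$ that sends $v$ to $\tilde v$ and $g$ to $\tilde g$, and is covered by a flat unitary isomorphism of the bundles over $U_v\setminus\Sigma$. Two triples are \emph{locally equivalent} if they have the same number of vertices of each type.
\end{definition}

Suppose that a number $f(\sigma)$ depends only on $\sigma\subset\St\sigma$ and on the restrictions of $g$ and $E$ to $U_\sigma$. The identity
\begin{equation}\label{eq:count}
\sum_{\sigma\in K}f(\sigma)=\sum_v\ \sum_{\sigma\ni v}\frac{f(\sigma)}{p(\sigma)}
\end{equation}
shows that the left-hand side takes the same value on locally equivalent triples.

\subsection{Determinant lines}\label{sub:det}
For a finite-dimensional graded space $V$, set $\det V=\bigotimes_j(\Lambda^{\rm top}V^j)^{(-1)^j}$. As we only use norms, signs are ignored. We need two canonical isomorphisms \cite{KM,Mi}.
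\begin{itemize}
\item If $F$ is a finite-dimensional complex, then $\det F\cong\det H(F)$.
\item If $F$ has a finite filtration and $H(\gr F)$ is finite-dimensional, then $\det H(F)\cong\det H(\gr F)$. This is natural for filtered maps that induce isomorphisms on $H(\gr)$. In finite dimension, it corresponds to $\det F=\det\gr F$.
\end{itemize}
A Hermitian structure on a finite-dimensional complex $F$ thus gives a norm $\|\cdot\|_F$ on $\det H(F)$. If $F$ is acyclic, with degree operator $N$ and Laplacian $\Delta$, the canonical element $1$ of this line satisfies
\begin{equation}\label{eq:finite}
\log\|1\|_F=\tfrac12\Str(N\log\Delta),\qquad\text{where }\Str(\cdot)=\Tr((-1)^N\,\cdot\,).
\end{equation}

A \emph{diagram} is a family of cochain complexes $F(\sigma)$, $\sigma\in K^+$, with functorial restriction maps $F(\sigma)\to F(\rho)$ for $\sigma\subset\rho$. Its augmented \v Cech complex is
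$$\widehat F=\bigoplus_{\sigma\in K^+}F(\sigma)[-p(\sigma)].$$
Its elements are written as alternating families $(\omega_{v_1\dots v_p})$. Its differential is $d+\delta$, where $d$ is $(-1)^p$ times the internal differential and $\delta$ is the \v Cech differential. Suppose that $\widehat F$ is acyclic and that each $H(F(\sigma))$ is finite-dimensional. The filtration by $p$ then sends $1$ to an element
$$\1_F\in\det H(\widehat F,d)=\bigotimes_{\sigma\in K^+}\det H(F(\sigma))^{(-1)^{p(\sigma)}}.$$
This element is preserved by maps of diagrams that are quasi-isomorphisms for every $\sigma$.

\section{Simplicial intersection chains}

\begin{quote}
We write down the residual decomposition and the join formula of \cite{CST} for a barycentric subdivision, with twisted coefficients. We deduce an inclusion--exclusion formula for the combinatorial norms.
\end{quote}

We filter $K'$ by the subdivided skeleta of $K$ of codimension at least $2$. This filtration is full. We use the lower middle perversity $\ovm(k)=\lfloor(k-2)/2\rfloor$, whose dual is
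$$\kappa(k)=k-2-\ovm(k)=\lfloor(k-1)/2\rfloor,\qquad k\geq2.$$
A simplex $\xi=[\widehat\sigma_0,\dots,\widehat\sigma_i]$ meets the interior of $\sigma_l$ in dimension $l$. So it is \emph{allowable} if and only if
\begin{equation}\label{eq:allow}
i-l\geq\kappa(\codim\sigma_l)+2\qquad\text{whenever }\codim\sigma_l\geq2.
\end{equation}
Neither an allowable simplex nor any of its facets is contained in $\Sigma$. If $\xi\not\subset\Sigma$, the set $\xi\setminus\Sigma$ is convex, and we take as coefficients of $\xi$ the flat sections of the dual bundle $E^*$ over it.

An \emph{intersection chain} is a combination of allowable simplices whose boundary is also such a combination. For a subcomplex $B\subset K'$, these chains form a complex $C^{\ovm}_*(B)$. We give it the Hermitian product induced by that of $E^*$, distinct simplices being orthogonal.

Let $C_\rho$ be the space of intersection chains all of whose simplices have root $\rho\in K$.

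\begin{lemma}\label{lem:residual}
For every $\sigma\in K^+$, there are orthogonal decompositions
$$C^{\ovm}_*(B_\sigma)=\bigoplus_{\rho\supset\sigma}C_\rho\qquad\text{and, if }\sigma\neq\emptyset,\qquad C^{\ovm}_*(\partial B_\sigma)=\bigoplus_{\rho\supsetneq\sigma}C_\rho .$$
\end{lemma}

\begin{proof}
Condition \eqref{eq:allow} involves only the number of vertices that follow $\widehat\sigma_l$. Deleting the first vertex therefore preserves allowability. Deleting any other vertex preserves the root. Thus a non-allowable facet of an allowable simplex $\xi$ has the same root as $\xi$.

Write an intersection chain as $\sum_\rho x_\rho$, according to the roots. The non-allowable part of $\partial x_\rho$ has root $\rho$, so it cannot cancel with that of another term. Hence it is zero, and $x_\rho\in C_\rho$. Chains with different roots involve different simplices, so they are orthogonal.
\end{proof}

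In the language of \cite{CST}, the clots of $K'$ are the vertices of $K$. Passing to the residual complex removes the roots of smallest dimension, and Lemma \ref{lem:residual} is the iteration of \cite[Proposition 2.3]{CST}. The next lemma is the join formula \cite[Proposition 2.5]{CST} in our setting.

\begin{lemma}\label{lem:join}
Let $\sigma\in K$ be of codimension $k\geq2$. The map $H^{\ovm}_i(\partial B_\sigma)\to H^{\ovm}_i(B_\sigma)$ is bijective for $i\leq\kappa(k)$, and $H^{\ovm}_i(B_\sigma)=0$ for $i>\kappa(k)$.
\end{lemma}

\begin{proof}
By \eqref{eq:allow}, a simplex $\widehat\sigma*\xi$ is allowable if and only if $\xi$ is allowable and $\dim\xi\geq\kappa(k)+1$. Moreover, $\partial(\widehat\sigma*x)=x-\widehat\sigma*\partial x$. So $C_\sigma=\widehat\sigma*Z$, where $Z\subset C^{\ovm}_*(\partial B_\sigma)$ consists of the cycles of degree $\kappa(k)+1$ and all chains of higher degree. Thus $C^{\ovm}_*(B_\sigma)$ is the mapping cone of the inclusion of $Z$, and the result follows.
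\end{proof}

We define a diagram of finite-dimensional Hermitian complexes by
$$I(\sigma)=\Hom(C^{\ovm}_*(B_\sigma),\C)=\bigoplus_{\rho\supset\sigma}C_\rho^*,\qquad\sigma\in K^+.$$
Its restriction maps are the orthogonal projections.

\begin{proposition}\label{prop:comb}
The complex $\widehat I$ is acyclic, and $\1_I$ has norm $1$ for the product of the norms $\|\cdot\|_{I(\sigma)}$.
\end{proposition}

\begin{proof}
Filter $\widehat I$ by the internal degree. The graded complex is $(\widehat I,\delta)$. By Lemma \ref{lem:residual}, it is the orthogonal sum, over $\rho\in K$, of the tensor products of $C^*_\rho$ with the augmented cochain complex of the simplex $\rho$. The latter complex is acyclic over $\Z$ and has an orthonormal $\Z$-basis, so its canonical element has norm $1$. Hence $\widehat I$ is acyclic and $\|1\|_{\widehat I}=1$. Computing the same norm with the filtration by $p$ gives the norm of $\1_I$.
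\end{proof}

\section{Square integrable forms}

\begin{quote}
We prove a polynomial bound for the eigenvalues of the $L^2$ complexes of $X$ and of its stars. We then identify their cohomology with that of the diagram $I$, and define the intersection torsion.
\end{quote}

For $\sigma\in K^+$, let $\Omega(\sigma)$ be the Hilbert space of $E$-valued $L^2$ forms on $U_\sigma\cap X^\circ$. The differential has its maximal domain, made of the forms whose distributional differential is in $L^2$. Cohomology always refers to the complex of domains.

This is a Hilbert complex \cite{BL}. The operator $D=d+d^*$ is self-adjoint on the intersection of the two domains, and we set $\Delta=D^2$. If the cohomology is finite-dimensional, then $d$ has closed range and the cohomology is isomorphic to $\ker\Delta$. In that case, there is a bounded operator $G$ with $dG+Gd=1-\pi$, where $\pi$ is the orthogonal projection on $\ker\Delta$.

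Up to equivalence of norms, these complexes are invariant under bi-Lipschitz homeomorphisms. They do not change if a subpolyhedron of codimension $2$ is removed from $X^\circ$, since such a set has capacity zero. In particular, subdividing $K$ does not change $\Omega(\emptyset)$.

We use the following result of Cheeger \cite[Section 3]{Ch80}, see also \cite{Yo}. Its proof, by integration along rays, is the same with coefficients in a flat unitary bundle.

\begin{theorem}[Cheeger]\label{thm:cone}
Let $M$ be a Riemannian manifold of dimension $k-1$ whose $L^2$-cohomology is finite-dimensional, let $cM$ be its metric cone of radius $1$, and let $Q$ be an open cube. Pull-back identifies the $L^2$-cohomology of $M$ with that of $Q\times M$ in all degrees, and with that of $Q\times cM$ in degrees $i<k/2$. The latter vanishes for $i\geq k/2$.
\end{theorem}

\subsection{The \v Cech complex}
The complexes $\Omega(\sigma)$ form a diagram. We give $\hO$ the orthogonal sum of the Hilbert structures. The operator $\delta$ is bounded and preserves the domain of $d$.

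\begin{lemma}\label{lem:h}
There are bounded operators $h$, $b$ on $\hO$, which lower $p$ by one and preserve the domain of $d$, such that
$$(d+s\delta)h+h(d+s\delta)=s+b\qquad\text{for all }s\in\R.$$
The norms of $\delta$, $h$, $b$ are bounded in terms of $\sup|dt_v|$ and of the maximal number of simplices in a star. For $s>0$, the complex $(\hO,d+s\delta)$ is acyclic.
\end{lemma}

\begin{proof}
Set $(h\omega)_{v_1\dots v_p}=\sum_vt_v\,\omega_{vv_1\dots v_p}$, each term being extended by zero. If $\alpha$ is in the domain on $U_{\sigma\cup v}$, then $t_v\alpha$ is in the domain on $U_\sigma$, because it is the limit of the forms $(t_v-\eta)_+\alpha$ in graph norm as $\eta\to0$.

The equality $\sum t_v=1$ gives $\delta h+h\delta=1$. The operator $b=dh+hd$ has components $\pm\sum_vdt_v\wedge\omega_{vv_1\dots v_p}$, so it is bounded. It is nilpotent and commutes with $d+s\delta$. Hence $h(s+b)^{-1}$ is a contraction for $s>0$.
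\end{proof}

\begin{proposition}\label{prop:weyl}
For each $\sigma\in K^+$, the operator $D$ of $\Omega(\sigma)$ has compact resolvent and has at most $C(1+\lambda)^n$ eigenvalues in $[-\lambda,\lambda]$.
\end{proposition}

\begin{proof}
Since stars are pseudomanifolds, it suffices to treat $\sigma=\emptyset$. We proceed in two steps.

\smallskip
\emph{Step 1: the cohomology is finite-dimensional.}
This is clear for $n=1$, and we use induction on $n$. For $\rho\in K$, the star of $\rho$ is the cone with apex $\widehat\rho$ on the pseudomanifold $\partial\rho*L_\rho$, which has dimension $n-1$. By Theorem \ref{thm:cone}, the space $H(\Omega(\rho))$ is finite-dimensional. As $\hO$ is acyclic, the same is true of $H(\Omega(\emptyset))$.

\smallskip
\emph{Step 2: small primitives.}
We use a Mayer--Vietoris estimate in the manner of \cite{McG}. Let $K_m$ be the $m$-fold edgewise subdivision of $K$ \cite{EG}, with the metric $m^2g_0$. It has $O(m^n)$ simplices. As $m$ varies, these simplices have finitely many shapes, and the stars contain a bounded number of them.

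Trivialize $E$ on the open $n$-simplices of $K$. Then $E$ is described by finitely many gluing matrices, so only finitely many bundles occur on the stars of the $K_m$. Consider the \v Cech complex of $K_m$, and let $G$ and $\pi$ be the direct sums of the operators of the stars. By Step 1 and Lemma \ref{lem:h}, the norms of $G$, $\delta$, $h$, $b$ are bounded independently of $m$, and $\pi$ has rank $O(m^n)$.

For a closed form $\omega$ on $X^\circ$, define
$$\omega_1=\delta\omega,\qquad\alpha_p=G\omega_p,\qquad\omega_{p+1}=-\delta\alpha_p\qquad(p\geq1).$$
Impose the $O(m^n)$ linear conditions $\pi\omega_p=0$. By induction, $d\omega_p=0$ and $d\alpha_p=\omega_p$. So $z=\omega-\sum_p\alpha_p$ is a cocycle for $d+\delta$. The component with $p=0$ of $h(1+b)^{-1}z$ is then a primitive $\beta$ of $\omega$, and $\|\beta\|\leq C\|\omega\|$.

For the metric $g_0$, and therefore for $g$, this inequality becomes $\|\beta\|\leq Cm^{-1}\|\omega\|$. If $\omega$ is also in the domain of $d^*$, the equality $\|\omega\|^2=\langle\beta,d^*\omega\rangle$ gives $\|d^*\omega\|\geq C^{-1}m\|\omega\|$. By the min-max principle, the spectral subspace of $dd^*$ on closed forms for $[0,(m/C)^2)$ has dimension $O(m^n)$. Since $dd^*$ and $d^*d$ have the same nonzero spectrum, the result follows.
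\end{proof}

\subsection{The de Rham isomorphism}
We recall Deligne's characterization of the intersection complex (\cite[Section 3]{GM}, \cite[Chapter V]{Bor}). Consider a complex of sheaves $\mathscr F$ on $X$, in non-negative degrees, with a quasi-isomorphism to $E$ over $X\setminus\Sigma$. Suppose that, for each point $x$ interior to a simplex $\sigma$ of codimension $k\geq2$,
\begin{enumerate}[(D1)]
\item $\mathscr H^i(\mathscr F)_x=0$ for $i>\kappa(k)$;
\item $\mathscr H^i(\mathscr F)_x\to\varinjlim_{V\ni x}\mathbb H^i(V\setminus\sigma;\mathscr F)$ is bijective for $i\leq\kappa(k)$.
\end{enumerate}
Then $\mathscr F$ is obtained from $E$ by successive derived direct images and truncations. Two such complexes are related, in the derived category, by a unique isomorphism extending the identity of $E$. The same holds over any open subset of $X$.

\begin{proposition}\label{prop:derham}
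There are canonical isomorphisms $H(\Omega(\sigma))\cong H(I(\sigma))$, $\sigma\in K^+$, which send $\1_\Omega$ to $\1_I$. For $\sigma\neq\emptyset$, the isomorphism depends only on $\sigma\subset\St\sigma$ and on the restriction of $E$ to $U_\sigma\setminus\Sigma$.
\end{proposition}

\begin{proof}
Let $\mathscr I$ be the direct sum of the constant sheaves $C_\rho^*$ on the closed simplices $\rho\in K$. As $\partial C_\rho\subset\bigoplus_{\rho'\supset\rho}C_{\rho'}$, the differential of $I(\emptyset)$ makes $\mathscr I$ a complex of sheaves. Its summands are acyclic on any open set that meets each simplex in a convex set.

Therefore $I(\sigma)$ computes $\mathbb H(U_\sigma;\mathscr I)$, and also the stalks of $\mathscr I$ along the interior of $\sigma$. Likewise, $\bigoplus_{\rho\supsetneq\sigma}C_\rho^*$ computes the target of (D2). Over $X\setminus\Sigma$, the complex $\mathscr I$ resolves $E$. By Lemmas \ref{lem:residual} and \ref{lem:join}, it satisfies (D1) and (D2).

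Let $\mathscr L$ be the complex of fine sheaves on $X$ made of the forms that are locally $L^2$, together with their differential. It also resolves $E$ over $X\setminus\Sigma$. A point interior to $\sigma$ has a basis of neighbourhoods bi-Lipschitz to $Q\times cL_\sigma$. Removing $\sigma$ leaves $Q\times(0,1)\times L_\sigma$, whose hypercohomology is the $L^2$-cohomology of $L_\sigma$, as one sees by exhausting it with products. Since $i<k/2$ means $i\leq\kappa(k)$, Theorem \ref{thm:cone} gives (D1) and (D2). This is the argument of \cite{Ch80,CGM}.

Let $x$ be interior to $\sigma\in K$. The homotheties with centre $x$ and ratio $r\in(0,1]$ send $U_\sigma$ onto a basis of neighbourhoods of $x$. Integration along rays between the ratios $r$ and $1$ is a bounded homotopy operator. So the map $H(\Omega(\sigma))\to\mathscr H(\mathscr L)_x$ is bijective. In particular, the cohomology sheaves of $\mathscr L$ are constant on open simplices. By \cite[Proposition 8.1.4]{KS}, the map $\mathbb H(U_\sigma;\mathscr L)\to\mathscr H(\mathscr L)_x$ is bijective too.

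Choose an injective resolution $\mathscr L\to\mathscr J$, and a map $\mathscr I\to\mathscr J$ representing the canonical isomorphism. We obtain maps of diagrams
$$\Omega(\sigma)\longrightarrow\mathscr J(U_\sigma)\longleftarrow I(\sigma),$$
which are quasi-isomorphisms for $\sigma\neq\emptyset$. The three augmented \v Cech complexes are acyclic, so this also holds for $\sigma=\emptyset$. Thus $\1_\Omega$ corresponds to $\1_I$. The last assertion follows from uniqueness over $U_\sigma$.
\end{proof}

\begin{definition}\label{def:tau}
Let $|\cdot|$ be the norm on $\det H(\Omega(\sigma))$ given by the $L^2$ product of harmonic forms. We define $\tau(\sigma)>0$ by
$$|\cdot|=\tau(\sigma)\,\|\cdot\|_{I(\sigma)}.$$
The \emph{intersection torsion} of the triple is $\tau(K,g,E)=\tau(\emptyset)$.
\end{definition}

Propositions \ref{prop:comb} and \ref{prop:derham} give
\begin{equation}\label{eq:tau}
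\log|\1_\Omega|=\sum_{\sigma\in K^+}(-1)^{p(\sigma)}\log\tau(\sigma).
\end{equation}

\begin{remark}
Suppose that $E$ is a bundle of rank $r$ on all of $X$. Then $C_\rho=C_\rho(\Z)\otimes E^*_{\widehat\rho}$, where $C_\rho(\Z)$ is the lattice of integral intersection chains with root $\rho$. One may use $\Z$-bases of these lattices instead of orthonormal bases, as is customary for R-torsion. This changes $\log\tau$ by $r$ times a sum of the form \eqref{eq:count} that does not involve $E$. The Main Theorem therefore holds with either convention.
\end{remark}

\section{Analytic torsion}

\begin{quote}
We introduce a truncated analytic torsion, which exists for every triple. Its inclusion--exclusion defect is computed by deforming the \v Cech differential. The heat traces that appear in this computation are then shown to be local.
\end{quote}

Let $\gamma$ be Euler's constant. For $0<\eps\leq1$, set
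$$\ell_\eps(\mu)=\int_\eps^\infty e^{-t\mu}\,\frac{dt}t\quad(\mu>0),\qquad\ell_\eps(0)=-\log\eps-\gamma.$$
Then $\ell_\eps(\mu)=-\log\mu+\ell_\eps(0)+O(\mu)$ as $\mu\to0$. The \emph{truncated torsion} of $\Omega(\sigma)$ is defined by
$$\log T_\eps(\sigma)=\frac12\sum_j(-1)^j\,j\,\Tr\ell_\eps(\Delta_j).$$
The traces converge by Proposition \ref{prop:weyl}.

\subsection{Deformation of the \v Cech differential}
On $\hO$, let $N$ be the total degree and $P$ the multiplication by $p$. For $s\geq0$, set
$$d_s=d+s\delta,\qquad D_s=d_s+d_s^*=D_0+s(\delta+\delta^*),\qquad\Delta_s=D_s^2,$$
$$\vartheta_\eps(s)=\Str\big(Pe^{-\eps\Delta_s}\big).$$
For $s>0$, we have $d_s=s^Pd_1s^{-P}$. At $s=0$, the nonzero eigenvalues cancel in the supertrace. So $\vartheta_\eps(0)$ is the integer
\begin{equation}\label{eq:chi}
\chi=\sum_{\sigma\in K}(-1)^{p(\sigma)}p(\sigma)\sum_j(-1)^j\dim H^j(\Omega(\sigma)).
\end{equation}

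\begin{lemma}\label{lem:estimates}
The following bounds hold, with constants independent of $s$ and $\eps$.
\begin{enumerate}[\rm(a)]
\item The operator $D_s$ has at most $C(1+s+\lambda)^n$ eigenvalues in $[-\lambda,\lambda]$.
\item For $s\leq1$, we have $|\vartheta_\eps(s)-\chi|\leq Cs\,\eps^{-n/2}$.
\item There is $s_0$ such that, for $s\geq s_0$, we have $\Delta_s\geq as^2$ and
$$\Tr e^{-\eps\Delta_s}\leq C(s+\eps^{-1/2})^ne^{-a\eps s^2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operator $A=\delta+\delta^*$ is bounded, so this follows from Proposition \ref{prop:weyl}.

(b) Duhamel's formula reads
$$e^{-\eps\Delta_s}-e^{-\eps\Delta_0}=-s\int_0^\eps e^{-r\Delta_s}(D_sA+AD_0)e^{-(\eps-r)\Delta_0}\,dr.$$
One of the two times $r$ and $\eps-r$ is at least $\eps/2$. We bound the corresponding factor in trace norm by (a), and the other in operator norm, using $\|De^{-rD^2}\|\leq r^{-1/2}$. The trace norm of the right-hand side is then at most $Cs\,\eps^{(1-n)/2}$.

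(c) For $x$ in the domain of $D_s$, Lemma \ref{lem:h} gives
$$(s-\|b\|)\|x\|^2\leq|\langle hx,d_s^*x\rangle|+|\langle hd_sx,x\rangle|\leq2\|h\|\,\|x\|\,\|D_sx\|.$$
This proves the first inequality. The second follows from it and from (a).
\end{proof}

\begin{proposition}\label{prop:deform}
For every triple and every $\eps\in(0,1]$,
$$\sum_{\sigma\in K^+}(-1)^{p(\sigma)}\log\frac{T_\eps(\sigma)}{\tau(\sigma)}
=\int_0^1(\vartheta_\eps(s)-\chi)\frac{ds}s+\int_1^\infty\vartheta_\eps(s)\frac{ds}s-\frac\chi2\,\ell_\eps(0).$$
\end{proposition}

\begin{proof}
Set $u(s)=\frac12\Str(N\ell_\eps(\Delta_s))$. The total degree is the sum of the form degree and $p$, so
\begin{equation}\label{eq:u0}
u(0)=\sum_{\sigma\in K^+}(-1)^{p(\sigma)}\log T_\eps(\sigma)+\frac\chi2\,\ell_\eps(0).
\end{equation}

\emph{Step 1: the variation.}
For $s>0$, the operator $\Delta_s$ is invertible by Lemma \ref{lem:h}. In each degree, it is a holomorphic family of type (B) with compact resolvent \cite[Chapter VII]{Ka}. The square roots of its eigenvalues vary with speed at most $\|A\|$. By Lemma \ref{lem:estimates}(a), we may differentiate $u$ term by term.

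At a given $s$, choose an orthonormal basis of eigenvectors made of pairs $(x,y)$ with $d_sx=\lambda y$ and $d_s^*y=\lambda x$. Let $j$ be the degree of $x$. From $s\,\partial_sd_s=[P,d_s]$, we get
$$s\,\langle\dot\Delta_sx,x\rangle=s\,\langle\dot\Delta_sy,y\rangle=2\lambda^2\big(\langle Py,y\rangle-\langle Px,x\rangle\big),$$
in the sense of quadratic forms. We have $\ell_\eps'(\mu)=-e^{-\eps\mu}/\mu$ and $(-1)^jj+(-1)^{j+1}(j+1)=-(-1)^j$. So the pair contributes
$$(-1)^je^{-\eps\lambda^2}\big(\langle Py,y\rangle-\langle Px,x\rangle\big)$$
to $su'(s)$. Summing over the pairs gives $su'(s)=-\vartheta_\eps(s)$.

By Lemma \ref{lem:estimates}(c) and the inequality $\ell_\eps(\mu)\leq e^{-\eps\mu}/(\eps\mu)$, the function $u$ tends to $0$ at infinity. Therefore
\begin{equation}\label{eq:us}
u(s)=\int_s^\infty\vartheta_\eps(r)\,\frac{dr}r .
\end{equation}

\emph{Step 2: the limit $s\to0$.}
Let $W=\ker\Delta_0$, and let $\pi$ and $G$ be the operators of $(\hO,d)$. Since $G\delta$ raises $p$, it is nilpotent. The homological perturbation lemma gives a differential $\partial^s$ on $W$ and a chain map $\iota_s\colon(W,\partial^s)\to(\hO,d_s)$, defined by
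$$\iota_s=(1+sG\delta)^{-1}|_W,\qquad\partial^s=s\,\pi\delta\iota_s.$$
The map $\iota_1$ respects the filtration by $p$ and induces the inclusion of $W$ on the graded complexes. So $(W,\partial^1)$ is acyclic, and its canonical element in $\det W$ is $\1_\Omega$. As $\partial^s=s^P\partial^1s^{-P}$ and $\Str(P|_W)=\chi$, the canonical element of $(W,\partial^s)$ is $s^\chi\1_\Omega$.

Fix $\mu_0>0$ below the positive spectrum of $\Delta_0$. Let $\pi_s$ be the spectral projection of $\Delta_s$ on $[0,\mu_0]$, and let $W_s$ be its range. Then $\pi_s\iota_s\colon(W,\partial^s)\to(W_s,d_s)$ is a chain map. As $s\to0$, the projection $\pi_s$ tends to $\pi$ in norm and $\iota_s$ tends to the inclusion. For small $s$, the map $\pi_s\iota_s$ is therefore an isomorphism, and the modulus of its determinant tends to $1$ in each degree. Hence
$$\log\|1\|_{W_s}=\chi\log s+\log|\1_\Omega|+o(1).$$
By \eqref{eq:finite} and the expansion of $\ell_\eps$ at $0$, the eigenvalues in $[0,\mu_0]$ contribute
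$$-\log\|1\|_{W_s}+\tfrac12\ell_\eps(0)\Str(N|_W)+o(1)$$
to $u(s)$. The contribution of the other eigenvalues is continuous at $s=0$. We obtain
$$\lim_{s\to0}\big(u(s)+\chi\log s\big)=u(0)-\log|\1_\Omega|.$$
By \eqref{eq:us} and Lemma \ref{lem:estimates}(b), this limit is the sum of the two integrals in the statement. We conclude with \eqref{eq:tau} and \eqref{eq:u0}.
\end{proof}

\subsection{Locality of the heat traces}
We use the wave equation method of \cite{CGT}. The point is that $\delta$ commutes with functions, so the propagation speed does not depend on $s$.

\begin{proposition}\label{prop:local}
Let $(K,g,E)$ and $(\tilde K,\tilde g,\tilde E)$ be locally equivalent, and let $f$ be a function of the two degrees $N$ and $P$. For all $s\geq0$ and $\eps\in(0,1]$,
$$\big|\Tr(fe^{-\eps\Delta_s})-\Tr(fe^{-\eps\tilde\Delta_s})\big|\leq C(1+s)^ne^{-a/\eps}.$$
\end{proposition}

\begin{proof}
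Set $\eta=1/(2n+2)$ and consider the Lipschitz partition of unity
$$\phi_v=\frac{(t_v-\eta)_+}{\sum_w(t_w-\eta)_+}.$$
Choose a bijection $v\mapsto\tilde v$ that preserves types. It suffices to compare the traces of $fe^{-\eps\Delta_s}\phi_v$ and $fe^{-\eps\tilde\Delta_s}\phi_{\tilde v}$.

\smallskip
\emph{Step 1: propagation.}
A Lipschitz function $\phi$ on $X$ acts on $\hO$. It commutes with $\delta$ and $\delta^*$, and preserves the domain of $d$ with bounded commutator. By adjunction, it also preserves the domain of $d^*$, and $[D_s,\phi]=[D_0,\phi]$ is Clifford multiplication by $\pm d\phi$.

Let $c_0$ be a bound for all the $|dt_v|$ in both triples. For $R>0$, differentiating the squared norm with respect to $r$ gives
$$\|e^{-Rt_v}e^{irD_s}x\|\leq e^{Rc_0|r|}\|e^{-Rt_v}x\|.$$
Let $R\to\infty$. If $x$ is supported in $\{t_v\geq\eta\}$ and $|r|\leq r_0=\eta/(2c_0)$, we find that $e^{irD_s}x$ is supported in $\{t_v\geq\eta/2\}$.

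\smallskip
\emph{Step 2: comparison of the waves.}
The elements of $\hO$ that vanish outside $U_v$ are the families of $L^2$ forms on the sets $U_{\sigma\cup v}\cap X^\circ$, where $\sigma$ is empty or belongs to $\St v$. An isomorphism of types gives a unitary map $J$ from this subspace onto the corresponding one for $\tilde v$. It commutes with $N$, $P$, $\delta$, $\delta^*$, and sends $\phi_v$ to $\phi_{\tilde v}$.

On elements supported in $\{t_v\geq\eta/2\}$, the map $J$ also respects $d$, $d^*$ and their domains. For $d$, this is the locality of distributional derivatives. For $d^*$, multiply the test forms by a Lipschitz function that equals $1$ on $\{t_v\geq\eta/3\}$ and $0$ on $\{t_v\leq\eta/4\}$. By Step 1 and uniqueness for the wave equation,
\begin{equation}\label{eq:wave}
Je^{irD_s}\phi_v=e^{ir\tilde D_s}\phi_{\tilde v}J\qquad\text{for }|r|\leq r_0.
\end{equation}

\emph{Step 3: the traces.}
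Let $\psi$ be a smooth even function supported in $[-r_0,r_0]$ and equal to $1$ near $0$. Write $e^{-\eps\lambda^2}=k_\eps(\lambda)+q_\eps(\lambda)$, with
$$k_\eps(\lambda)=(4\pi\eps)^{-1/2}\int\psi(r)\,e^{-r^2/4\eps}e^{ir\lambda}\,dr.$$
Integration by parts gives $|q_\eps(\lambda)|\leq Ce^{-a/\eps}(1+|\lambda|)^{-n-1}$. By Lemma \ref{lem:estimates}(a), the trace norms of $q_\eps(D_s)$ and $q_\eps(\tilde D_s)$ are at most $C(1+s)^ne^{-a/\eps}$. By \eqref{eq:wave}, the trace class operators $fk_\eps(D_s)\phi_v$ and $fk_\eps(\tilde D_s)\phi_{\tilde v}$ have the same trace. This proves the bound.
\end{proof}

\section{Simplicial versus analytic}

\begin{quote}
We prove that the quotient of the analytic torsion by the intersection torsion depends only on the types of the vertices. The two parts of the Main Theorem follow.
\end{quote}

Let $\Delta_j$ be the Laplacian of $\Omega(\emptyset)$ in degree $j$. Its zeta function $\zeta_j(z)=\sum\mu^{-z}$, summed over the positive eigenvalues, converges for $\operatorname{Re}z>n/2$ by Proposition \ref{prop:weyl}.

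\begin{theorem}\label{thm:main}
Let $(K,g,E)$ and $(\tilde K,\tilde g,\tilde E)$ be locally equivalent triples. The functions $\zeta_j-\tilde\zeta_j$ are entire and
$$\frac12\sum_j(-1)^j\,j\,(\zeta_j-\tilde\zeta_j)'(0)=\log\tau(K,g,E)-\log\tau(\tilde K,\tilde g,\tilde E).$$
\end{theorem}

\begin{proof}
\emph{Step 1: removal of the truncation.}
Set $w_j(t)=\Tr e^{-t\Delta_j}-\Tr e^{-t\tilde\Delta_j}$ and $b_j=\dim\ker\Delta_j-\dim\ker\tilde\Delta_j$. Apply Proposition \ref{prop:local} with $s=0$, taking for $f$ the projection on the component $p=0$ in degree $j$. It gives $w_j(t)=O(e^{-a/t})$ as $t\to0$. Consequently,
$$(\zeta_j-\tilde\zeta_j)(z)=\frac1{\Gamma(z)}\left(\int_0^1w_j(t)\,t^{z-1}dt+\int_1^\infty(w_j(t)-b_j)\,t^{z-1}dt\right)-\frac{b_j}{\Gamma(z+1)}$$
is entire. Its derivative at $0$ is
$$\int_0^1w_j\frac{dt}t+\int_1^\infty(w_j-b_j)\frac{dt}t-\gamma b_j=\lim_{\eps\to0}\big(\Tr\ell_\eps(\Delta_j)-\Tr\ell_\eps(\tilde\Delta_j)\big).$$
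It remains to show that
\begin{equation}\label{eq:goal}
\log\frac{T_\eps(\emptyset)}{\tau(\emptyset)}-\log\frac{\tilde T_\eps(\emptyset)}{\tilde\tau(\emptyset)}\longrightarrow0\qquad\text{as }\eps\to0.
\end{equation}

\emph{Step 2: cancellation of the stars.}
We subtract the identities of Proposition \ref{prop:deform} for the two triples. For $\sigma\neq\emptyset$, the number $T_\eps(\sigma)$ depends only on the data over $U_\sigma$. So does $\tau(\sigma)$, by Proposition \ref{prop:derham}. By \eqref{eq:count}, the sums over the nonempty simplices cancel. For the same reason, \eqref{eq:chi} gives $\chi=\tilde\chi$. The left-hand side of \eqref{eq:goal} is thus equal to
$$\int_0^\infty\big(\vartheta_\eps(s)-\tilde\vartheta_\eps(s)\big)\frac{ds}s .$$

\emph{Step 3: estimate of the integral.}
We suppose $1/\eps\geq s_0$ for both triples, and distinguish three ranges.
\begin{itemize}
\item For $s\leq1$, take the geometric mean of the bounds of Lemma \ref{lem:estimates}(b) and Proposition \ref{prop:local}. It gives $|\vartheta_\eps-\tilde\vartheta_\eps|\leq Cs^{1/2}\eps^{-n/4}e^{-a/\eps}$, and this range contributes $O(\eps^{-n/4}e^{-a/\eps})$.
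\item For $1\leq s\leq1/\eps$, Proposition \ref{prop:local} bounds the contribution by $C\eps^{-n}e^{-a/\eps}$.
\item For $s\geq1/\eps$, Lemma \ref{lem:estimates}(c) bounds it by
$$C\int_{1/\eps}^\infty s^{n-1}e^{-a\eps s^2}ds=C\eps^{-n/2}\int_{\eps^{-1/2}}^\infty r^{n-1}e^{-ar^2}dr.$$
\end{itemize}
The three contributions tend to $0$, which proves \eqref{eq:goal}.
\end{proof}

For locally equivalent triples, we write $\log(T/\tilde T)$ for the left-hand side of Theorem \ref{thm:main}. This agrees with $(*)$ whenever $T$ and $\tilde T$ are separately defined.

\begin{corollary}\label{cor:ratio}
Let $E_1$, $E_2$ be flat unitary bundles on $X\setminus\Sigma$ that are isomorphic over each open star of a vertex. This holds, in particular, if they have the same rank and are defined on all of $X$. Then
$$\frac{T(K,g,E_1)}{T(K,g,E_2)}=\frac{\tau(K,g,E_1)}{\tau(K,g,E_2)}.$$
If the intersection cohomology vanishes for both bundles, this number depends neither on $g$ nor on the subdivision of $K$.
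\end{corollary}

\begin{proof}
Each vertex has the same type in the two triples, so Theorem \ref{thm:main} applies. A flat unitary bundle on $X$ is trivial on open stars, which gives the particular case. In the acyclic case, the right-hand side does not involve $g$, and the left-hand side is unchanged by subdivision.
\end{proof}

Call a triple \emph{regular} if its zeta functions extend meromorphically to a neighbourhood of $\{\operatorname{Re}z\geq0\}$, without pole at $0$. Its analytic torsion is then defined by $(*)$. Cheeger's heat trace expansion \cite{Ch83} shows that closed piecewise flat Witt spaces are regular for the trivial bundle. By Theorem \ref{thm:main}, they are regular for every flat unitary bundle on $X$.

\begin{corollary}\label{cor:local}
There is a real function $c$ on the set of types such that every regular triple satisfies
$$\log T(K,g,E)=\log\tau(K,g,E)+\sum_vc(\mathrm{type\ of\ }v).$$
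If $E$ is defined on all of $X$, the sum equals $\operatorname{rank}E$ times a number that depends only on $(K,g)$.
\end{corollary}

\begin{proof}
Fix the dimension $n$. Let $\Lambda$ be the free abelian group on the types. To a regular triple, we associate the sum $\nu\in\Lambda$ of the types of its vertices and the number $\log T-\log\tau$. Both are additive under disjoint unions. By Theorem \ref{thm:main}, the second depends only on the first. It therefore defines a homomorphism on the subgroup of $\Lambda$ generated by the elements $\nu$. As $\R$ is divisible, this homomorphism extends to $\Lambda$, and we let $c$ be its restriction to the basis.

For the last assertion, compare $E$ with the trivial bundle of the same rank by Corollary \ref{cor:ratio}. Both $\log T$ and $\log\tau$ are additive under direct sums of bundles.
\end{proof}

\begin{remark}
A covering of $X$ of finite degree $k$, with the induced data, is locally equivalent to $k$ copies of $(K,g,E)$. For a regular triple, the difference $\log T-\log\tau$ is thus multiplied by $k$. Along any tower of finite coverings, the analytic torsion and the intersection torsion, in logarithm and divided by the degree, differ by a constant.
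\end{remark}

\end{document}
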